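# Cutoff for the Ising model on random regular graphs up to the critical temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Glauber dynamics for the ferromagnetic Ising model on a random Δ-regular graph has cutoff whenever (Δ−1) tanh β < 1. The window has constant order, uniformly in the initial state. Above this threshold, zero-field mixing is exponentially slow. More generally, bounded susceptibility implies cutoff on all bounded-degree graphs whose balls have subexponential treewidth. The proof is based on the update support of Lubetzky and Sly.

## 1. Introduction

Let $G=(V,E)$ have $n$ vertices and maximum degree at most $\Delta\ge2$. The Ising measure on $\{\pm1\}^V$ is
$$\pi(\sigma)\propto\exp\Big(\sum_{uv\in E}J_{uv}\sigma_u\sigma_v+\sum_v h_v\sigma_v\Big).$$
"Inverse temperature $\beta$" means $J\equiv\beta$. In the heat-bath Glauber dynamics $(X_t)$, with semigroup $P_t$, each spin is resampled at rate one from its conditional law. Put
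$$d_x(t)=\|P_t(x,\cdot)-\pi\|_{\rm TV},\qquad t_x(\varepsilon)=\inf\{t:d_x(t)\le\varepsilon\},\qquad t_{\rm mix}(\varepsilon)=\max_x t_x(\varepsilon).$$
A sequence of chains has *cutoff* if $t_{\rm mix}(\varepsilon)/t_{\rm mix}(1-\varepsilon)\to1$ for all $\varepsilon\in(0,1)$.

### Previous results

Cutoff is expected throughout the high-temperature phase. In particular, Peres conjectured it on transitive graphs whenever $t_{\rm mix}=O(\log n)$ [11, Conjecture 1]. It is known in these cases:

- On the complete graph, up to the critical point (Levin, Luczak and Peres [11]).
- On graphs of subexponential growth, under a uniform log-Sobolev inequality (Lubetzky and Sly [13]).
- On $(\mathbb Z/n\mathbb Z)^d$, up to the critical point, with a constant window (Lubetzky and Sly [14]).
- On arbitrary graphs, when $\beta\Delta$ is below a small absolute constant (Lubetzky and Sly [15]).
- On bounded-degree graphs at temperatures high enough to give positive Bakry–Émery curvature, with a constant window from every initial state (Pedrotti and Salez [17]).

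On a random $\Delta$-regular graph, the critical point is given by $(\Delta-1)\tanh\beta_c=1$. Mossel and Sly [16] proved $t_{\rm mix}=O(\log n)$ for $\beta<\beta_c$. For $\beta>\beta_c$ and zero field, mixing is exponentially slow (see [16] and its references). Can, van der Hofstad and Kumagai [2] proved cutoff up to $\beta_c$ for the *annealed* model, in which the Gibbs weights are averaged over the graph.

For the model on the graph itself, cutoff was, to my knowledge, known only in the perturbative ranges of [15, 17]. Even one-step contraction fails before $\beta_c$. For $\Delta=3$, Dobrushin's condition is $\tanh\beta<1/3$, whereas $\tanh\beta_c=1/2$.

### New results

**Theorem 1.** Fix $\Delta\ge3$, $0\le\beta<\beta_c$ and a field $h\in\mathbb R$. There is $C$ such that, with probability tending to one, a uniformly random $\Delta$-regular graph satisfies $t_{\rm mix}(1/4)\asymp\log n$ and
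$$t_x(\varepsilon)-t_x(1-\varepsilon)\le C\log(1/\varepsilon)\qquad\text{for all }x\text{ and all }\varepsilon\in(0,\tfrac12).\tag{1}$$
In particular, there is cutoff with a window of order one.

This follows from a deterministic theorem. Let $\Gamma(u,v)$ be the expectation of $\sigma_u\sigma_v$ with the same couplings and *zero* field. Assume
$$0\le J_{uv}\le b,\qquad |h_v|\le b,\qquad \max_v\sum_u\Gamma(u,v)\le\chi.\tag{H}$$
Write $B_v(r)$ for the ball of radius $r$ about $v$, and also for the subgraph it induces.

**Theorem 2.** For all $\Delta,b,\chi$ there are $\eta>0$ and $r_0$ with the following property. Suppose (H) holds and that, for one integer $r\ge r_0$, every ball $B_v(r)$ has treewidth at most $e^{\eta r}$. Then (1) holds with $C=C(\Delta,b,\chi,r)$.

Say that a bounded-degree sequence $G_n$ has *subexponential local treewidth* if
$$\limsup_n\max_v\operatorname{tw}(B_v(r))\le e^{o(r)}.$$
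Examples are graphs of subexponential growth, graphs of diverging girth (including Ramanujan Cayley graphs of large girth), and planar graphs. The property is preserved under Cartesian products with graphs of subexponential growth.

**Corollary 3.** Let $G_n$ have degrees at most $\Delta$ and diverging size, and fix $\beta\ge0$. Cutoff and (1) hold for large $n$ in each of the following cases.

(a) $G_n$ has subexponential local treewidth, $(\Delta-1)\tanh\beta<1$, and the fields are bounded.

(b) $G_n$ is transitive with subexponential local treewidth, the field is zero, and the relaxation time is bounded.

(c) All balls of $G_n$ of some radius $\ell_n\to\infty$ are isomorphic, as rooted graphs, to those of an infinite transitive graph $G_\infty$ with $\operatorname{tw}(B(r))\le e^{o(r)}$. Moreover $\beta<\beta_c(G_\infty)$ and the fields are bounded.

(d) The girth diverges, the fields are bounded, and the couplings have *arbitrary signs* with $|J_{uv}|\le\beta$ and $(\Delta-1)\tanh\beta<1$.

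We do not prove Peres's conjecture for all transitive graphs, and we do not compute the cutoff location.

### Method

The key idea of [13] is the *update support*: the set of initial spins on which the final configuration still depends, once the updates are given. There, a barrier dynamics and a log-Sobolev inequality show that the support splits into small, distant clusters. This reduces the problem to a product chain. That geometric splitting is unavailable on an expander.

We first show that it is not needed: it suffices that each single vertex is unlikely to lie in the support (Section 3). We then prove this one-point estimate in three steps.

1. Barriers placed on small separators show that few vertices of a ball remember the initial state (Section 4).
2. Hypercontractivity shows that an equilibrium configuration heals after any small perturbation, even an adversarially chosen one (Section 5).
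3. Together, these make the spread of dependence subcritical (Section 6).

## 2. Preliminaries

Unless stated otherwise, $c,C>0$ and "large" depend only on $\Delta,b,\chi$. We use $|B_v(\rho)|\le\Delta^{\rho+1}$. The configuration $x^{A\pm}$ is $x$ with the spins of $A$ set to $\pm1$.

### 2.1 Updates and supports

Let $p_v(x)$ be the conditional probability that $\sigma_v=+1$ given the other spins of $x$. Then $\kappa\le p_v\le1-\kappa$ for some $\kappa=\kappa(\Delta,b)>0$.

Each vertex has a rate-one Poisson process of updates, with independent uniform marks $\omega\in[0,1]$. An update sets the spin to $+1$ exactly when $\omega\le p_v$. The updates in $(s,t]$ define a random map $\Phi_{s,t}$ on configurations, which is monotone when $J\ge0$. All chains below use the same updates.

A *causal path* of length $j\ge0$ in $(s,t]$ is a walk $v_0,\dots,v_j$ together with updates of $v_1,\dots,v_j$ at increasing times in $(s,t]$. If $x,y$ differ only on $A$, then $\Phi_{s,t}(x)$ and $\Phi_{s,t}(y)$ differ only at endpoints of causal paths from $A$.

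In an interval of length $t$, the expected number of causal paths of length at least $\ell$ that start at a given vertex is at most
$$\sum_{j\ge\ell}\frac{(\Delta t)^j}{j!}\le\exp(e^\theta\Delta t-\theta\ell)\qquad(\theta\ge0).\tag{2}$$
The same holds for paths that end at a given vertex.

Define
$$S_{s,t}(v)=\{u:\ \Phi_{s,t}(x^{v+})_u\ne\Phi_{s,t}(x^{v-})_u\text{ for some }x\},\qquad Q(t)=\max_v\mathbb E|S_{0,t}(v)|.$$
The update support is $\Lambda_{s,t}=\{v:S_{s,t}(v)\ne\emptyset\}$. Thus $\mathbb P(v\in\Lambda_{s,t})\le Q(t-s)$.

Changing spins one at a time shows that $\Phi_{s,t}(x)$ depends only on $x|_{\Lambda_{s,t}}$, and that
$$S_{0,t+s}(v)\subset\bigcup_{w\in S_{0,t}(v)}S_{t,t+s}(w).\tag{3}$$
By independence and (2),
$$Q(t+s)\le Q(t)Q(s),\qquad Q(t)\le e^{\Delta t}.\tag{4}$$

### 2.2 Equilibrium inputs

Assume (H). We use three published results.

**Boundary influence.** Ding, Song and Sun [4, Theorem 1.1] proved the following for ferromagnetic Ising models with arbitrary fields, including infinite ones. Changing a pinned spin at $z$ from $-1$ to $+1$ raises the probability of $\{\sigma_u=+1\}$ by at most $\Gamma(u,z)$.

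Let $\pi^{W\pm}$ be $\pi$ conditioned on all spins of $W$ being $\pm1$. Changing the pinned spins one at a time gives
$$\pi^{W+}(\sigma_u=+1)-\pi^{W-}(\sigma_u=+1)\le\sum_{z\in W}\Gamma(u,z).\tag{5}$$

**Summable decay.** Simon's inequality [21] states that $\Gamma(v,u)\le\sum_{z\in W}\Gamma(v,z)\Gamma(z,u)$ if $W$ separates $v$ from $u$.

Let $\ell_0=\lceil2\chi\rceil$. By (H), some sphere $W$ about $v$, of radius between $1$ and $\ell_0$, has $\sum_{z\in W}\Gamma(v,z)\le1/2$. So the left side of (6) is at least halved when $\rho$ increases by $\ell_0$, and
$$\max_v\sum_{u:\,d(u,v)>\rho}\Gamma(v,u)\le Ce^{-c\rho}.\tag{6}$$

**Log-Sobolev inequality.** Bauerschmidt and Dagallier [1, Theorem 1.1] bound the log-Sobolev constant of a ferromagnetic Ising measure from below, for unit flip rates. Their bound depends only on the norm of the coupling matrix and the zero-field susceptibility, and is uniform in the field.

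Our flip rates are at least $\kappa$. By Griffiths' inequality, the susceptibility of an induced subgraph is at most $\chi$. Hence the dynamics on any $U\subset V$, with the other spins frozen, has log-Sobolev constant at least $c$.

We use two standard consequences [3, 8]. First, entropy decay and Pinsker's inequality show that at time $t$, from any start, this dynamics is within total variation
$$C|U|^{1/2}e^{-ct}\tag{7}$$
of its equilibrium. Second, for some $\alpha=\alpha(\Delta,b,\chi)>0$ and all $q>1$,
$$\|P_tf\|_{L^{q'}(\pi)}\le\|f\|_{L^q(\pi)},\qquad q'=1+(q-1)e^{\alpha t}.\tag{8}$$

## 3. Small update supports imply cutoff

This section uses neither monotonicity nor any geometry beyond the degree bound. The orthogonality argument is in the spirit of the revealment inequality of Schramm and Steif [20]. The final passage from variance decay to cutoff follows Pedrotti and Salez [17].

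**Proposition 4.** Suppose $\kappa\le p_v\le1-\kappa$ and $Q(t)\le Ke^{-\gamma t}$ for all $t$. Put $K'=Ke^\Delta/(\kappa(1-e^{-\gamma}))$. Then for all $x,f$ and $s,t\ge0$,
$$\operatorname{Var}_x\big(P_sf(X_t)\big)\le K'e^{-\gamma s}\operatorname{Var}_x\big(f(X_{t+s})\big).\tag{9}$$
Consequently, $t_x(\varepsilon)-t_x(1-\varepsilon)\le\gamma^{-1}\log(K'/\varepsilon^3)$.

**Proof.** Let $F=f(X_{t+s})$, and assume $\mathbb EF=0$. Put
$$g_\tau=P_{t+s-\tau}f,\qquad \partial_vg(y)=g(y^{v+})-g(y^{v-}).$$
For an interval $I\subset[0,t]$, define
$$\mathcal V(I)=\int_I\sum_v\mathbb E\big[\big(p_v(1-p_v)(\partial_vg_\tau)^2\big)(X_\tau)\big]\,d\tau.$$
The process $g_\tau(X_\tau)$ is a martingale. The flip rate at $v$ is $p_v$ or $1-p_v$, so it is at most $p_v(1-p_v)/\kappa$. Taking the expected quadratic variation gives
$$\operatorname{Var}_x(g_t(X_t))\le\kappa^{-1}\mathcal V((0,t]).\tag{10}$$

Fix $I=(t',t'']\subset(0,t]$ of length at most one. For an update $e=(v,\tau,\omega_e)$ with $\tau\in I$, set
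$$p_e=p_v(X_{\tau-}),\qquad a_e=\partial_vg_\tau(X_{\tau-}),\qquad \xi_e=\mathbf 1_{\{\omega_e\le p_e\}}-p_e.$$
The conditional mean of $F$ just after this update is $g_\tau(X_{\tau-}^{v-})+a_e\mathbf 1_{\{\omega_e\le p_e\}}$. Therefore
$$\mathbb E\Big[F\sum_ea_e\xi_e\Big]=\mathbb E\sum_ea_e^2p_e(1-p_e)=\mathcal V(I).\tag{11}$$

Let $R(v,\tau)$ be the indicator that some causal path in $(\tau,t'']$ leads from $v$ to $\Lambda_{t'',t+s}$. Write $R_e$ for its value at $e$. For fixed $(v,\tau)$ it depends only on updates after $\tau$. By (2) and independence of the updates before and after $t''$,
$$\mathbb ER(v,\tau)\le\delta_I:=e^\Delta Q(t+s-t'').$$

Now condition on the sites and times of all updates, and on the marks after $t''$. The $R_e$ are then fixed, and the remaining marks are independent and uniform. This has two consequences.

- If $R_e=0$, then $F$ does not depend on $\omega_e$. Neither do $a_e$ and $p_e$. Hence $Fa_e\xi_e$ has conditional mean zero.
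- In chronological order, the variables $a_e\xi_e$ are martingale differences, so they are orthogonal.

Put $M=\sum_eR_ea_e\xi_e$. The first point and (11) give $\mathbb E[FM]=\mathcal V(I)$. The second gives
$$\mathbb EM^2=\mathbb E\sum_eR_ea_e^2p_e(1-p_e)\le\delta_I\mathcal V(I).$$
The inequality follows from the Mecke formula and the independence of $R(v,\tau)$ from $X_{\tau-}$. By Cauchy–Schwarz,
$$\mathcal V(I)\le\delta_I\,\mathbb EF^2.$$
Sum this over the intervals $(t-j-1,t-j]\cap(0,t]$ for $j\ge0$, and use (10). This proves (9). Letting $t\to\infty$ gives the same inequality at stationarity.

Now suppose $d_x(t)\le1-\varepsilon$, and put $\mu=P_t(x,\cdot)$. The probability measure $\nu$ proportional to $\min(\mu,\pi)$ satisfies $\nu\le\mu/\varepsilon$ and $\nu\le\pi/\varepsilon$. For an indicator $f$, let $g=P_sf$. Then
$$|\mu g-\pi g|\le|\nu g-\mu g|+|\nu g-\pi g|\le\frac{\sqrt{\operatorname{Var}_\mu g}+\sqrt{\operatorname{Var}_\pi g}}{\sqrt\varepsilon}\le\sqrt{\frac{K'e^{-\gamma s}}{\varepsilon}}.$$
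Thus $d_x(t+s)\le\varepsilon$ for $s=\gamma^{-1}\log(K'/\varepsilon^3)$. ∎

By (4), it remains to find one bounded time at which $Q\le1/2$. We assume (H) in Sections 4–6.

## 4. Few vertices of a ball remember the initial state

For $U\subset V$, the *barrier chains* $X^{U,\pm}$ start from all $\pm1$ and ignore the updates outside $U$. Let
$$D_t^U=\{u\in U:X_t^{U,+}(u)\ne X_t^{U,-}(u)\}.$$
Write $X^\pm=X^{V,\pm}$ and $D_t=D_t^V$.

The set $D^U_t$ depends only on the updates in $U$. By monotonicity, $D_t^U\cap U'\subset D_t^{U'}$ whenever $U'\subset U$. Let $\partial U$ denote the outer vertex boundary of $U$ in $G$.

**Lemma 5.** For $u\in U$,
$$\mathbb P(u\in D_t^U)\le\sum_{z\in\partial U}\Gamma(u,z)+Ce^{-ct}.$$
In particular, $\mathbb P(u\in D_t)\le Ce^{-ct}$.

**Proof.** Let $U'=U\cap B_u(\rho)$. By monotonicity, (5) and (7),
$$\begin{aligned}\mathbb P(u\in D_t^U)&\le\mathbb P(X_t^{U',+}(u)=+1)-\mathbb P(X_t^{U',-}(u)=+1)\\&\le\sum_{z\in\partial U'}\Gamma(u,z)+C\Delta^{\rho/2}e^{-ct}.\end{aligned}$$
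Vertices of $\partial U'\setminus\partial U$ are at distance greater than $\rho$ from $u$. Apply (6) to them, and take $\rho$ to be a small multiple of $t$. ∎

The next lemma is the only place where treewidth is used. The important point is that $m$ is arbitrary while $K_0$ is fixed.

**Lemma 6.** There is $K_0=K_0(\Delta,b,\chi)\ge2$ with the following property. Let $R\ge1$ be an integer, $N=\Delta^{R+1}$, $a\in(0,1)$ and $r\ge K_0R$. Suppose $\operatorname{tw}(B_w(r))+1\le N^a$. Then for every $t\ge r$ and every integer $m\ge1$,
$$\mathbb P\big(|D_t\cap B_w(R)|>N^{3a}\big)\le C_{a,m}N^{1-am},$$
where $C_{a,m}$ depends only on $a,m,\chi$.

**Proof.** Put $H=B_w(r)$, and call the vertices of $B_w(R)$ *marked*. There are at most $N$ of them. By Lemma 5 and (6), we can choose $K_0$ so that, for every $U\subset H$ and every marked $u\in U$,
$$\mathbb P(u\in D_t^U)\le\sum_{z\in\partial U\cap H}\Gamma(u,z)+\frac1N.\tag{12}$$

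*Separators.* Suppose $U\subset H$ has $k\ge1$ marked vertices. Then there is $W(U)\subset U$, of size at most $N^{2a}$, such that each component of $U\setminus W(U)$ has at most $kN^{-a}$ marked vertices.

This is standard [18], and we recall the argument. Root a tree decomposition of $U$ with bags of size at most $N^a$. Take a lowest node whose subtree covers more than $kN^{-a}$ marked vertices. Put its bag into $W(U)$, discard all vertices covered by its subtree, and repeat while such a node exists. There are at most $N^a$ rounds. Each component of $U\setminus W(U)$ is either covered by a child subtree in some round or lies in the final remainder, so it satisfies the required bound.

*A hierarchy of pieces.* Let $H$ be the piece of level zero. The children of a piece $U$ are the components of $U\setminus W(U)$ that contain a marked vertex.

A piece of level $j$ has at most $N^{1-aj}$ marked vertices, so there are at most $L=\lfloor1/a\rfloor+1$ levels. Each level has at most $N$ pieces.

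*Moments.* Let $Z(U)$ be the number of marked vertices in $D_t^U$. If $U_i$ are the children of $U$, then
$$Z(U)\le N^{2a}+\sum_iZ(U_i).$$
The $Z(U_i)$ are independent, because the $U_i$ are disjoint.

All the sets $\partial U_i\cap H$ lie in the union of the separators of $U$ and its ancestors. This union has size at most $LN^{2a}$. Summing (12) over marked vertices and using (H) gives
$$\sum_i\mathbb EZ(U_i)\le\chi LN^{2a}+1.$$

Rosenthal's inequality [19] for independent nonnegative variables states that
$$\mathbb E\Big(\sum_iZ_i\Big)^m\le C_m\Big[\Big(\sum_i\mathbb EZ_i\Big)^m+\sum_i\mathbb EZ_i^m\Big].$$
It yields
$$\mathbb EZ(U)^m\le C'_{a,m}\Big(N^{2am}+\sum_i\mathbb EZ(U_i)^m\Big).$$
Iterating through the at most $L$ levels gives $\mathbb EZ(H)^m\le C_{a,m}N^{1+2am}$. Since $|D_t\cap B_w(R)|\le Z(H)$, Markov's inequality finishes the proof. ∎

## 5. Equilibrium heals small perturbations

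Let $\Psi_t(y,A)$ be the expected number of vertices at which $\Phi_{0,t}(y^{A+})$ and $\Phi_{0,t}(y^{A-})$ differ. It is increasing in $A$. By (2),
$$\Psi_t(y,A\cup A')\le\Psi_t(y,A)+e^{\Delta t}|A'\setminus A|.\tag{13}$$

**Lemma 7.** There is $\delta\in(0,1)$ such that, for all large $T$ and all $A\subset V$ with $|A|\le e^{\delta T}$,
$$\pi\{y:\Psi_T(y,A)>e^{-\delta T}\}\le\exp(-e^{2\delta T}).$$

The doubly exponential bound will allow a union bound over $A$.

**Proof.** *Step 1: an $L^q$ bound.* Fix any set $A'$, and let $y\sim\pi$. By the FKG inequality, the law of $y^{A'+}$ is stochastically dominated by $\pi^{A'+}$. The chain from $y^{A'+}$ is therefore dominated at all times by the stationary chain with $A'$ frozen at $+1$. The symmetric statement holds for $y^{A'-}$.

By (5), the two chains differ at $u$ at time $t$ with probability at most $\sum_{z\in A'}\Gamma(u,z)$. By Lemma 5, this probability is also at most $Ce^{-ct}$. Using (6), for every $\rho\ge0$,
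$$\|\Psi_t(\cdot,A')\|_{L^1(\pi)}\le\sum_{z\in A'}\sum_u\min\{\Gamma(u,z),Ce^{-ct}\}\le C|A'|\big(\Delta^\rho e^{-ct}+e^{-c\rho}\big).$$
Taking $\rho$ to be a small multiple of $t$ bounds this by $C|A'|e^{-c't}$.

Also $\|\Psi_t(\cdot,A')\|_\infty\le|A'|e^{\Delta t}$. By interpolation, there are constants $q>1$ and $c_1\in(0,1)$ such that
$$\|\Psi_t(\cdot,A')\|_{L^q(\pi)}\le C|A'|e^{-c_1t}.\tag{14}$$

*Step 2: a short initial run.* Define
$$\lambda=\frac{c_1}{8\log\Delta},\qquad \theta=\frac{\Delta+3}{\lambda},\qquad \zeta=\frac1{2\Delta e^\theta},\qquad \delta=\min\Big\{\frac{c_1}8,\frac{\alpha\zeta}3\Big\}.$$
Let $s=\zeta T\le T/2$. Let $A'$ be the set of vertices within distance $\lambda T$ of $A$, so that $|A'|\le\Delta e^{c_1T/4}$. By (14), the function $\psi=\Psi_{T-s}(\cdot,A')$ satisfies
$$\|\psi\|_{L^q(\pi)}\le Ce^{-c_1T/4}\le Ce^{-2\delta T}.$$

Run the chains from $y^{A-}$, $y$ and $y^{A+}$ for time $s$. Let $D'$ be the set where the outer two differ. Outside $D'$, all three agree. By (2),
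$$\mathbb E|D'\setminus A'|\le|A|e^{T/2-(\Delta+3)T}.$$
The Markov property, monotonicity and (13) now give
$$\Psi_T(y,A)\le\mathbb E\,\Psi_{T-s}\big(\Phi_{0,s}(y),A'\cup D'\big)\le P_s\psi(y)+|A|e^{-2T}.\tag{15}$$

*Step 3: hypercontractivity.* Let $q'=1+(q-1)e^{\alpha s}$, which is at least $e^{2\delta T}$ for large $T$. By (8) and Markov's inequality,
$$\pi\{P_s\psi>e\|\psi\|_{L^q(\pi)}\}\le e^{-q'}.$$
Outside this event, (15) is at most $Ce^{-2\delta T}+e^{(\delta-2)T}$. For large $T$ this is at most $e^{-\delta T}$. ∎

## 6. The update support is subcritical

**Proposition 8.** There are $\eta>0$, $r_0$ and $C$ such that, under the hypotheses of Theorem 2, $Q(t_*)\le1/2$ for some $t_*\le Cr$.

**Proof.** *Parameters.* Take $K_0$ from Lemma 6 and $\delta$ from Lemma 7. Set
$$\theta=2+2\log\Delta,\qquad K_1=e^\theta\Delta+2,\qquad a=\frac{\delta}{6K_1\log\Delta},\qquad \eta=\frac{a\log\Delta}{2K_0}.$$
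Given a large $r$, let
$$R=\lfloor r/K_0\rfloor,\qquad T=R/K_1,\qquad N=\Delta^{R+1}.$$
Then
$$r\le2K_0K_1T,\qquad N^{3a}\le e^{\delta T},\qquad e^{\eta r}+1\le N^a.$$
In particular, Lemma 6 applies at every vertex.

*Good vertices.* Let $Y_t=\Phi_{0,t}(Y_0)$, where $Y_0\sim\pi$ is independent of the updates. Let $\mathcal F_t$ be generated by $Y_0$ and the updates up to time $t$.

Fix $t\ge r$ and put $A_w=D_t\cap B_w(R)$. Call $w$ *good* if
$$|A_w|\le e^{\delta T}\qquad\text{and}\qquad\Psi_T(Y_t,A_w)\le e^{-\delta T}.$$
Otherwise call it *bad*. These events belong to $\mathcal F_t$.

The set $A_w$ is correlated with $Y_t$. We therefore apply Lemma 7 to all subsets of $B_w(R)$ of size at most $e^{\delta T}$. Since $Y_t\sim\pi$, Lemmas 6 and 7 give
$$\mathbb P(w\text{ bad})\le C_{a,m}N^{1-am}+(N+1)^{e^{\delta T}}\exp(-e^{2\delta T}).$$
Here $m$ is arbitrary and $\log N\asymp T$. Hence, for every fixed $K_*$ and all $r$ large enough in terms of $K_*$,
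$$\mathbb P(w\text{ bad})\le e^{-K_*T}\qquad\text{for all }w\text{ and all }t\ge r.\tag{16}$$

*Offspring.* Let $O_w$ count the vertices of $D_{t+T}$ that are reached from $w$ by a causal path in $(t,t+T]$. By (2), we always have $\mathbb E[O_w\mid\mathcal F_t]\le e^{\Delta T}$. We claim that
$$\mathbb E[O_w\mid\mathcal F_t]\le e^{-\delta T/2}\qquad\text{if }w\text{ is good}.\tag{17}$$

Each vertex $u$ counted by $O_w$ is of one of three types.

1. $d(u,w)>R/2$. Then $u$ ends a causal path from $w$ of length at least $R/2$.
2. $d(u,w)\le R/2$, and some causal path in $(t,t+T]$ of length at least $R/2$ ends at $u$.
3. Neither of the above holds.

By (2), the expected number of vertices of the first two types is at most
$$2\Delta^{R+1}\exp(e^\theta\Delta T-\theta R/2)=2\Delta e^{-2T}.$$

For a vertex $u$ of the third type, no causal path from outside $B_w(R)$ reaches $u$. Since $X_t^-\le Y_t\le X_t^+$, we have $X_t^\pm=Y_t^{A_w\pm}$ on $B_w(R)$. It follows that $\Phi_{t,t+T}(Y_t^{A_w+})$ and $\Phi_{t,t+T}(Y_t^{A_w-})$ differ at $u$. The conditional expected number of such vertices is at most $\Psi_T(Y_t,A_w)\le e^{-\delta T}$. This proves (17) for large $T$.

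*Iteration.* Fix $v$ and write $S_t=S_{0,t}(v)$, which is $\mathcal F_t$-measurable. Monotonicity gives $S_{t+T}\subset D_{t+T}$. Together with (3), this yields
$$|S_{t+T}|\le\sum_{w\in S_t}O_w.$$
Therefore
$$\mathbb E|S_{t+T}|\le e^{-\delta T/2}\,\mathbb E|S_t|+e^{\Delta T}\sum_w\mathbb P(w\in S_t,\ w\text{ bad}).\tag{18}$$

Define constants, independent of $r$, by
$$j_*=\lceil4K_0K_1\Delta/\delta\rceil+1,\qquad K_2=2K_0K_1+j_*,\qquad K_3=e\Delta K_2+\Delta+2.$$
Let $t_*=r+j_*T\le K_2T$.

For $t\in[r,t_*]$, split the sum in (18) according to whether $d(v,w)\le K_3T$. Use (16) for the near vertices, and (2) with parameter $1$ for the far ones. The last term of (18) is then at most
$$e^{\Delta T}\Big(\Delta^{K_3T+1}e^{-K_*T}+e^{(e\Delta K_2-K_3)T}\Big).$$
Choose $K_*=K_3\log\Delta+\Delta+2$. This expression becomes $(\Delta+1)e^{-2T}$, which is at most $e^{-T}$ for large $T$.

Start from $\mathbb E|S_r|\le e^{\Delta r}$ and apply (18) a total of $j_*$ times:
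$$\mathbb E|S_{t_*}|\le e^{\Delta r-j_*\delta T/2}+j_*e^{-T}\le e^{-\delta T/2}+j_*e^{-T}\le\tfrac12,$$
provided $r\ge r_0(\Delta,b,\chi)$. ∎

## 7. Proofs of the main results

**Proof of Theorem 2.** Proposition 8 and (4) give
$$Q(t)\le e^{\Delta t_*}2^{-\lfloor t/t_*\rfloor}\qquad\text{for all }t\ge0.\tag{19}$$
Proposition 4 then gives (1). ∎

Maximising over $x$ in (1) gives
$$t_{\rm mix}(\varepsilon)-t_{\rm mix}(1-\varepsilon)\le C\log(1/\varepsilon).$$
Hayes and Sinclair [9] proved that the continuous-time mixing time of Glauber dynamics on bounded-degree graphs is at least $c\log n$. Hence (1), with a uniform constant, implies cutoff. Under (H), Lemma 5 also gives $d_x(t)\le Cne^{-ct}$, so $t_{\rm mix}(1/4)\asymp\log n$.

**Proof of Theorem 1.** Let $\vartheta=\tanh\beta$. Fisher's inequality [7] bounds $\Gamma(u,v)$ by the sum of $\vartheta^{\text{length}}$ over self-avoiding walks from $u$ to $v$. So (H) holds with $b=\max(\beta,|h|)$ and
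$$\chi=1+\frac{\Delta\vartheta}{1-(\Delta-1)\vartheta}.\tag{20}$$

Fix $r\ge r_0$ with $e^{\eta r}\ge2$. A fixed graph with more edges than vertices occurs in a random $\Delta$-regular graph with probability $O(1/n)$ [10, Chapter 9]. Thus, with probability tending to one, every ball of radius $r$ contains at most one cycle, and so has treewidth at most $2$. Theorem 2 applies. ∎

**Proof of Corollary 3.** In (a)–(c), the treewidth hypothesis of Theorem 2 holds for a fixed large $r$ and all large $n$. It therefore suffices to bound $\chi$.

(a) Use (20).

(b) The function $\sum_v\sigma_v$ has Dirichlet form at most $n$. By transitivity, its variance is $n\sum_u\Gamma(u,v)$. So the susceptibility is at most the relaxation time.

(c) The susceptibility of $G_\infty$ is finite for $\beta<\beta_c(G_\infty)$ [5]. Hence there is $\ell$ such that, in the free zero-field model on $B_o(\ell)$, the correlations between $o$ and the sphere of radius $\ell$ sum to at most $1/2$. Lieb's refinement [12] of Simon's inequality allows its first factor to be computed in this ball. Once $\ell_n\ge\ell$, the maximal susceptibility $\chi_n$ of $G_n$ satisfies $\chi_n\le\Delta^{\ell+1}+\chi_n/2$, so it is bounded.

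(d) On a tree, changing the signs of some spins makes all couplings nonnegative. At those vertices we also replace $\omega$ by $1-\omega$, so $Q$ is unchanged. By (19) and (20), there is a time $t_1$ such that $Q(t_1)\le1/4$ for every tree with the given bounds on degrees, couplings and fields.

Suppose $B_v(\ell)$ is a tree, and compare the dynamics on $G_n$ with the dynamics on this tree. The two sets $S_{0,t_1}(v)$ agree at a vertex $u\in B_v(\rho)$ unless a causal path of length at least $\ell-\rho$ ends at $u$. By (2), on $G_n$,
$$Q(t_1)\le\tfrac14+e^{e\Delta t_1}\big(e^{-\rho}+\Delta^{\rho+1}e^{-(\ell-\rho)}\big).$$
Choose $\rho$ large, and then $\ell$ large. Since the girth diverges, $Q(t_1)\le1/2$ for all large $n$. Now apply (4) and Proposition 4, neither of which requires monotonicity. ∎

## References

The FKG and Griffiths inequalities can be found in [6].

1. R. Bauerschmidt and B. Dagallier, *Log-Sobolev inequality for near critical Ising models*, Comm. Pure Appl. Math. 77 (2024); arXiv:2202.02301.
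2. V. H. Can, R. van der Hofstad and T. Kumagai, *Glauber dynamics for Ising models on random regular graphs: cut-off and metastability*, ALEA 18 (2021).
3. P. Diaconis and L. Saloff-Coste, *Logarithmic Sobolev inequalities for finite Markov chains*, Ann. Appl. Probab. 6 (1996).
4. J. Ding, J. Song and R. Sun, *A new correlation inequality for Ising models with external fields*, Probab. Theory Related Fields 186 (2023); arXiv:2107.09243.
5. H. Duminil-Copin and V. Tassion, *A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model*, Comm. Math. Phys. 343 (2016).
6. S. Friedli and Y. Velenik, *Statistical Mechanics of Lattice Systems*, Cambridge University Press, 2017.
7. M. E. Fisher, *Critical temperatures of anisotropic Ising lattices. II. General upper bounds*, Phys. Rev. 162 (1967).
8. L. Gross, *Logarithmic Sobolev inequalities*, Amer. J. Math. 97 (1975).
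9. T. Hayes and A. Sinclair, *A general lower bound for mixing of single-site dynamics on graphs*, Ann. Appl. Probab. 17 (2007).
10. S. Janson, T. Łuczak and A. Ruciński, *Random Graphs*, Wiley, 2000.
11. D. Levin, M. Luczak and Y. Peres, *Glauber dynamics for the mean-field Ising model: cut-off, critical power law, and metastability*, Probab. Theory Related Fields 146 (2010).
12. E. Lieb, *A refinement of Simon's correlation inequality*, Comm. Math. Phys. 77 (1980).
13. E. Lubetzky and A. Sly, *Cutoff for general spin systems with arbitrary boundary conditions*, Comm. Pure Appl. Math. 67 (2014); arXiv:1202.4246.
14. E. Lubetzky and A. Sly, *Information percolation and cutoff for the stochastic Ising model*, J. Amer. Math. Soc. 29 (2016).
15. E. Lubetzky and A. Sly, *Universality of cutoff for the Ising model*, Ann. Probab. 45 (2017).
16. E. Mossel and A. Sly, *Exact thresholds for Ising–Gibbs samplers on general graphs*, Ann. Probab. 41 (2013).
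17. F. Pedrotti and J. Salez, *The local product condition implies cutoff*, arXiv:2607.05345 (2026).
18. N. Robertson and P. Seymour, *Graph minors. II. Algorithmic aspects of tree-width*, J. Algorithms 7 (1986).
19. H. Rosenthal, *On the subspaces of $L^p$ ($p>2$) spanned by sequences of independent random variables*, Israel J. Math. 8 (1970).
20. O. Schramm and J. Steif, *Quantitative noise sensitivity and exceptional times for percolation*, Ann. of Math. 171 (2010).
21. B. Simon, *Correlation inequalities and the decay of correlations in ferromagnets*, Comm. Math. Phys. 77 (1980).
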